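\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\title{Nearby Lagrangian fibers with essential projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Lagrangian disk in $T^*\R^n$ which is a cotangent fiber near infinity, and whose projection misses a round sphere $S^k$, determines a class in $\pi_n(S^{n-k-1})$. Ekholm and Smith proved that this class is stably trivial. We show that it need not be trivial, and that it can survive any prescribed number of suspensions. Examples exist in a set of dimensions of positive density, and they are Hamiltonian isotopic to the fiber in $T^*\R^n$. This gives negative answers to questions of C\^ot\'e--Dimitroglou Rizell and Asplund--Deshmukh--Pieloch. The construction applies the braid relation for Dehn twists to a family of functions with one critical point.
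\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

The nearby Lagrangian conjecture has recently been disproved \cite{OpenAI}, but its homotopical version is a theorem: a closed exact Lagrangian in a cotangent bundle projects to the base by a simple homotopy equivalence \cite{AbKr}. This paper concerns the corresponding statement for cotangent fibers, and shows that it is false.

Let $Q$ be an $n$-manifold and $x_0\in Q$. A \emph{nearby fiber} is a properly embedded Lagrangian $L\cong\R^n$ in $T^*Q$ which coincides with $T^*_{x_0}Q$ off a compact set. Its projection extends over the point at infinity to a map $f_L\colon S^n\to Q$. Answering a question of Eliashberg, Ekholm and Smith proved that $f_L$ is null-homotopic when $Q=\R^n\setminus\{0\}$ and $n>3$ \cite[Theorem 1.1]{ES}. They also considered $Q=\R^n\setminus S^k$, where $S^k$ is a round sphere and $0<k<n-1$. Here $f_L$ defines a class
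\[
[f_L]\in\pi_n(S^n\setminus S^k)\cong\pi_n(S^{m}),\qquad m=n-k-1,
\]
and they showed that this class is stably trivial \cite[Corollary 1.2]{ES}. In particular it is zero if $n\le 2m-2$.

Asplund, Deshmukh and Pieloch \cite{ADP} extended the vanishing in the stable range to Weinstein sectors. C\^ot\'e and Dimitroglou Rizell \cite{CDR} proved that nearby fibers over open Riemann surfaces of finite type are Hamiltonian unknotted. They asked whether, for an arbitrary orientable base, $f_L$ is null-homotopic whenever $L$ misses some fiber. Our main result shows that the stabilization in \cite{ES} cannot be removed, or even replaced by a fixed number of suspensions.

\begin{Theorem}\label{Thm:main}
There is a set $\cE$ of positive integers, with $\#(\cE\cap[1,Z])=O((\log Z)^C)$ for some constant $C$, for which the following holds. Let $r\ge0$, let $\mu\notin\cE$ be a positive multiple of $2^{r+2}$, and put
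\[
n=8\mu-7-r,\qquad k=7\mu-7.
\]
Then there is a nearby fiber $L\subset T^*(\R^n\setminus S^k)$ such that the $r$-fold suspension of $[f_L]\in\pi_n(S^{n-k-1})$ is non-zero. Moreover, $L$ is the image of a cotangent fiber under a compactly supported Hamiltonian isotopy of $T^*\R^n$.
\end{Theorem}

For $r=0$ this gives a non-zero class in $\pi_{8m+1}(S^m)$ for almost all $m\equiv3\pmod 4$, hence an example in almost every dimension $n\equiv25\pmod{32}$. The examples can be transplanted to other bases.

\begin{Corollary}\label{Cor:closed}
Let $n$ and $k$ be as in Theorem \ref{Thm:main}, let $m=n-k-1$, and let $Q=S^m\times S^{n-m}$. There is a nearby fiber $L\subset T^*Q$, disjoint from some cotangent fiber, for which $f_L\colon S^n\to Q$ is essential. In particular, $L$ is not smoothly isotopic to a fiber with compact support.
\end{Corollary}

Thus the homotopical question of \cite[Section 1.1]{CDR} has a negative answer. So does \cite[Question 1.2]{ADP}, which asks whether nearby Lagrangian cocores are smoothly unknotted.

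Theorem \ref{Thm:main} comes from a general realization result. Let $J\colon\pi_d(SO(q))\to\pi_{q+d}(S^q)$ denote the unstable $J$-homomorphism.

\begin{Theorem}\label{Thm:realize}
Let $m\ge3$, $p\ge m$ and $q\ge m+2$, and let
\[
a\in\pi_{p-2}(S^{m-2}),\qquad b\in\pi_{q-1}(S^{p-1}),\qquad \gamma\in\pi_d(SO(q)).
\]
Assume that $\Sigma^ia=0$ and $\Sigma^jb=0$, where $i,j\ge1$ and $d\ge p+2i+j$. Put $n=q+d$ and $k=n-m-1$. Then there is a nearby fiber $L\subset T^*(\R^n\setminus S^k)$ with
\[
[f_L]=\Sigma^2a\circ\Sigma b\circ J\gamma\in\pi_n(S^m),
\]
which is the image of a fiber under a compactly supported Hamiltonian isotopy of $T^*\R^n$.
\end{Theorem}

The proof uses no holomorphic curves. We first construct a family of functions on a cobordism $M\subset S^d$, each with a single critical point, such that the position of this point traces out the class $\Sigma a\circ b$. The graphs of their differentials give Lagrangian spheres which meet a fixed Lagrangian sphere once, in a manifold glued from two open subsets of $T^*S^d$. The braid relation moves one sphere onto the other through the intersection point. This yields a $q$-parameter family of Lagrangian spheres with trace $\Sigma^2a\circ\Sigma b$. We insert its Lagrangian suspension into a Lagrangian plane along a copy of $S^d\times D^q$ whose framing is twisted by $\gamma$. For Theorem \ref{Thm:main} we take all three factors to be desuspensions of Whitehead squares, and we prove in Appendix \ref{Sec:appendix} that the composite is almost always non-zero.

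The first step is a variant of the Hatcher--Waldhausen construction \cite{Waldhausen}. Functions with one critical point were related to Lagrangian disks by Kragh \cite{Kragh}. The idea of turning families of handles into exotic examples appears in \cite{AIS} for Legendrians and in \cite{OpenAI} for embedded Lagrangians. The mechanism here is different, and no results of those three papers are used.

We do not determine where rigidity ends between $n=2m-2$ and $n=8m+1$. The set $\cE$ is effective, but we have not computed the smallest dimension that the argument gives.

\section{Functions with one critical point}\label{Sec:functions}

In this section we construct the family of functions. Here and in Sections \ref{Sec:spheres} and \ref{Sec:disks} we fix data as in Theorem \ref{Thm:realize}. Let $H\subset S^d$ be an open hemisphere with center $o$, and fix a smooth map $A\colon H\to SO(d+1)$ with $A(x)o=x$.

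\begin{Proposition}\label{Prop:functions}
There are a function $g\colon S^d\to\R$, a smooth family of functions $g_s\colon S^d\to\R$, $s\in S^{q-1}$, and a map $\rho$ from $M=\{|g|\le3\}$ to $S^{m-1}$, with the following properties.
\begin{enumerate}
\item $M\subset H$, the function $g$ has no critical points in $\{1\le|g|\le3\}$, and $g_s=g$ on $\{|g|\ge1\}$.
\item Each $g_s$ has exactly one critical point $c(s)$ in $M$. It is non-degenerate, and the germ of $g_s\circ A(c(s))$ at $o$ is independent of $s$.
\item The map $\rho\circ c\colon S^{q-1}\to S^{m-1}$ represents $\Sigma a\circ b$.
\end{enumerate}
\end{Proposition}

The hypotheses on $a$ and $b$ both enter through the following observation:
\begin{equation}\label{eq:loops}
\text{if $\Sigma^l\xi=0$, then $\xi$ followed by any map to an $l$-fold loop space is null.}
\end{equation}
Indeed, after translation to the base component, a map from a sphere $S$ to an $l$-fold loop space factors through $S\to\Omega^l\Sigma^lS$.

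\subsection{A bundle of handlebodies}
Let $e=d-j\ge p+2i$ and view $S^{m-1}$ in $\R^{e-1}\times\{0\}\subset\R^e$. Choose a proper function $h_*\colon\R^e\to[0,\infty)$ with no critical values in $[1,\infty)$, such that $h_*=1+x_e$ near $S^{m-1}\times[0,4]$ and such that $V_-=\{h_*\le1\}$ deformation retracts onto $S^{m-1}\subset\pa V_-$. For instance, $V_-$ can be a tubular neighborhood of a parallel copy of $S^{m-1}$, flattened on top.

Choose a function $\theta$, supported in a thin box around $\{0\}\times(0,4)$, such that $1+x_e+\theta$ takes values in $(1,5)$ on the box and has exactly two critical points. We take these to be a cancelling pair of indices $i$ and $i+1$, with critical values $2$ and $4$. Let $c_0$ be the first of them. For $z\in S^{m-1}$ put
\[
h_z(x)=h_*(x)+\theta(x-z),\qquad V_z=\{h_z\le3\}.
\]
Thus $V_z$ is $V_-$ with a collar and one $i$-handle attached, and the center of the handle is $z+c_0$. Following a descending gradient line from $c_0$, we find a path $\sigma$ from $0$ to $c_0$ such that $z+\sigma\subset\{h_z\le2\}$ for all $z$.

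The $V_z$ form a smooth bundle over $S^{m-1}$. Let $z_0$ be the base point, and write $V=V_{z_0}$, $h=h_{z_0}$ and $V'=\{h\le 5/2\}$. Let $v\colon S^{p-1}\to S^{m-1}$ be a smooth representative of $\Sigma a$.

\begin{Lemma}\label{Lem:handle}
There is a smooth family of embeddings $V'\to\inte V_{v(t)}$, $t\in S^{p-1}$, all equal to the identity near $V_-$, which is the inclusion at the base point.
\end{Lemma}

\begin{proof}
Let $\Emb_z$ be the space of embeddings $V'\to\inte V_z$ which are the identity near $V_-$. These spaces are the fibers of a fibration over $S^{m-1}$, based at the inclusion in $\Emb_{z_0}$. If $\pa$ is its connecting homomorphism, the obstruction to lifting $v$ is
\[
\pa(\Sigma a)=\pa(\id_{S^{m-1}})\circ a\in\pi_{p-2}(\Emb_{z_0}).
\]
Restriction to the core of the handle identifies $\Emb_{z_0}$, up to weak equivalence, with the space of normally framed embeddings of $D^i$ in $\inte V\setminus\inte V_-$ which are fixed near the boundary. By general position, its inclusion into the corresponding space of framed immersions is $(e-2i-1)$-connected. Since $e\ge p+2i$, the inclusion is injective on $\pi_{p-2}$.

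By the Smale--Hirsch theorem \cite{Hirsch}, the space of framed immersions is equivalent to the space of maps from $D^i$ to the frame bundle of the target with fixed boundary values. That space is non-empty, so it is equivalent to an $i$-fold loop space. As $\Sigma^ia=0$, the obstruction vanishes by \eqref{eq:loops}.
\end{proof}

\subsection{Stabilization}
The complements of the embeddings in Lemma \ref{Lem:handle} form a bundle of $h$-cobordisms, which may be non-trivial. We remove it using $b$.

By the isotopy extension theorem, the bundle $\{V_{v(t)}\}$ has a finite atlas of local trivializations $V\to V_{v(t)}$ which extend these embeddings. By uniqueness of collars we may assume that, for some small $\epsilon>0$, the trivializations carry $h$ to $h_{v(t)}$ on $\{h\ge3-\epsilon\}$. Choose a smooth function $\kappa\colon[0,3]\to(0,\infty)$ with $\kappa(h)=3-h$ for $h\le3-\epsilon$. On $V_z\times\R^j$ define
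\[
\hat h_z(x,\xi)=h_z(x)+\kappa(h_z(x))|\xi|^2,\qquad W_z=\{\hat h_z\le3\}\subset\R^d.
\]
The set $W_-=\{\hat h_z\le1\}$ is independent of $z$, and so is the function $\hat h_z$ near it. The only critical point of $\hat h_z$ with value in $[1,3]$ is $(z+c_0,0)$, and it is non-degenerate. Write $W=W_{z_0}$ and $z(s)=v(b(s))$, for a smooth representative of $b$.

\begin{Lemma}\label{Lem:trivial}
There is a smooth family of diffeomorphisms $\psi_s\colon W\to W_{z(s)}$, $s\in S^{q-1}$, equal to the identity near $W_-$.
\end{Lemma}

\begin{proof}
Over $\{h_z\le3-\epsilon\}$ the set $W_z$ is given by $|\xi|\le1$. Hence the products of our local trivializations with $\id_{\R^j}$ are local trivializations of the bundle $\{W_{v(t)}\}$. They are the identity near $W_-$, and their transition functions have compact support in
\[
W\cap\{h>9/4\}\ \cong\ \pa V\times\{(h,\xi): h>9/4,\ \kappa(h)|\xi|^2\le3-h\}\ \cong\ \pa V\times[0,\infty)\times\R^j.
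\]
The bundle is therefore classified by a map $S^{p-1}\to B\cG$, where $\cG$ is the group of compactly supported diffeomorphisms of the last manifold, with no condition on its boundary.

The little $j$-cubes act on $\cG$ by group homomorphisms $\cG\times\dots\times\cG\to\cG$, given by juxtaposition in $\R^j$. The connected space $B\cG$ is thus weakly equivalent to a $j$-fold loop space, by May's recognition theorem \cite{May}. As $\Sigma^jb=0$, the pull-back of the bundle by $b$ is trivial as a $\cG$-bundle, by \eqref{eq:loops}.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:functions}}
The functions $\hat h_{z(s)}\circ\psi_s$ on $W$ agree with $\hat h_{z_0}$ near $W_-$. By uniqueness of collars we may assume the same near $\pa W$. Identify $(\R^d,0)$ with $(H,o)$, and extend all these functions to $S^d$ by one fixed function which exceeds $3$ outside $W$. Compose with a suitable increasing diffeomorphism of $\R$ taking $[1,3]$ to $[-3,3]$. This turns $\hat h_{z_0}$ and $\hat h_{z(s)}\circ\psi_s$ into functions $g$ and $g_s$ satisfying (1), with $M=W\setminus\inte W_-$. The unique critical point of $g_s$ in $M$ is $c(s)=\psi_s^{-1}(z(s)+c_0,0)$.

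Let $\rho$ be the projection $W\to V\subset\{h_*\le5\}$ followed by a retraction onto $S^{m-1}$. The paths $\psi_s^{-1}(z(s)+\sigma,0)$ give a homotopy in $W$ from $s\mapsto(z(s),0)$ to $c$. This proves (3).

For (2), consider the germs of charts
\[
\chi_s(w)=\psi_s^{-1}\big((z(s)+c_0,0)+w\big),\qquad w\in\R^d\text{ small}.
\]
The germ $g_s\circ\chi_s$ is independent of $s$. The map $s\mapsto d\chi_s(0)\in GL_d(\R)$ is homotopic to the constant map with value the identity: slide along $z(s)+\sigma$ to $W_-$, where $\psi_s$ is the identity. The germs of $A(c(s))$ at $o$ form a second family of charts centered at $c(s)$. Their derivatives have the same property, since $A$ is defined on the contractible set $H$.

The two families are therefore homotopic through families of germs of charts centered at $c(s)$. By isotopy extension there are diffeomorphisms $\vartheta_s$, supported in small balls around $c(s)$, with $\vartheta_s\circ A(c(s))=\chi_s$ near $o$. Replacing $g_s$ by $g_s\circ\vartheta_s$ gives (2) and preserves (1) and (3). \qed

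\section{A family of Lagrangian spheres}\label{Sec:spheres}

In this section we convert the motion of the critical point into the motion of a Lagrangian sphere. The homotopy class gets suspended in the process.

\subsection{The ambient manifold}
Write $(x,y)$ for points of $T^*S^d$. Choose $\delta>0$ such that $|dg|>2\delta$ on $\{1\le|g|\le3\}$, and define open subsets of $T^*S^d$ by
\[
X_0=T^*\{|g|<2\},\qquad X_1=X_0\cup\{|y|<\delta\},\qquad X_2=X_0\cup\{|y-dg|<\delta\}.
\]
Let $X$ be obtained from the disjoint union of $X_1$ and $X_2$ by identifying the two copies of $X_0$. Since $X_1$ and $X_2$ are disjoint over $\{|g|=2\}$, the manifold $X$ is Hausdorff. It inherits the Liouville form $y\,dx$. Let $\iota\colon S^d\to X_1$ be the zero section and let $K$ be its image.

Fix a unit vector $\nu\in\R^{m+1}$. We identify $S^m$ with the unit sphere centered at $\nu$, with base point $0$. Extend $\rho$ to a map $S^d\to D^m$ and collapse $\pa D^m$ to the base point. After smoothing, this gives
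\[
u_0\colon S^d\to S^m\subset\R^{m+1},\qquad u_0|_M=0.
\]
Define $u\colon X\to S^m$ by $u=0$ on $X_1$ and $u(x,y)=u_0(x)$ on $X_2$.

\subsection{The braid relation in families}
Let $\tau$ be a model Dehn twist of $T^*S^d$. It is the antipodal map on the zero section, and its support can be taken arbitrarily thin. We use the following form of the braid relation, see \cite[Appendix]{Seidel1} and \cite[Section 5]{Seidel2}. If two parameterized Lagrangian spheres $K,K'$ in a symplectic manifold $U$ meet transversely in one point, then $\tau_K(K')$ and $\tau_{K'}^{-1}(K)$ are Lagrangian isotopic to the same surgery on $K\cup K'$. Consequently
\begin{equation}\label{eq:braid}
\tau_{K'}\tau_K(K')\ \text{is Lagrangian isotopic to $K$ in $U$.}
\end{equation}

\begin{Proposition}\label{Prop:spheres}
There is a smooth family of Lagrangian embeddings $\ell_s\colon S^d\to X$, $s\in D^q$, with $\ell_s=\iota$ near $\pa D^q$, such that for each $x\in S^d$ the map $s\mapsto u(\ell_s(x))$ represents $\Sigma^2a\circ\Sigma b\in\pi_q(S^m)$.
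\end{Proposition}

\begin{proof}
Extend the family $g_s$ over $D^q$ by linear interpolation with $g$. Extend $c$ to a smooth map $D^q\to H$ and put $A_s=A(c(s))$. For interior $s$ there is no condition on the critical points of $g_s$. Define symplectic embeddings
\[
\alpha_s\colon\{|y|<\delta\}\to X_1,\qquad \beta_s\colon\{|y|<\delta\}\to X_2,
\]
where $\alpha_s$ is the cotangent lift of $A_s$, and $\beta_s$ is that lift followed by fiberwise translation by $dg_s$. They take the zero section to $K$ and to the graph $K_s\subset X_2$ of $dg_s$, respectively. The twists $\alpha_s\tau\alpha_s^{-1}$ and $\beta_s\tau\beta_s^{-1}$ extend by the identity to $X$. Put
\[
\ell_s=(\beta_s\tau\beta_s^{-1})(\alpha_s\tau\alpha_s^{-1})\beta_s|_{S^d},\qquad s\in D^q.
\]
We will extend this family over two collars attached to $D^q$.

For $s\in S^{q-1}$, the spheres $K$ and $K_s$ meet in $X$ only at $c(s)$, and they meet transversely. Fix $s_0\in S^{q-1}$ and write $K'=K_{s_0}$. Near $(o,0)$ the map $\alpha_s^{-1}\beta_s$ is translation by $d(g_s\circ A_s)$, which is independent of $s\in S^{q-1}$ by Proposition \ref{Prop:functions}(2). Hence $\alpha_s\alpha_{s_0}^{-1}$ near $K$ and $\beta_s\beta_{s_0}^{-1}$ near $K'$ fit together. The resulting map is injective on $K\cup K'$, so it gives a family of symplectic embeddings
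\[
\Phi_s\colon U\to X,\qquad s\in S^{q-1},
\]
of a small simply connected neighborhood $U$ of $K\cup K'$. We take the support of $\tau$ so thin that both twists for $s_0$ are supported in $U$ and are conjugated by $\Phi_s$ to the twists for $s$. Then $\ell_s=\Phi_s\ell_{s_0}$ for $s\in S^{q-1}$.

By \eqref{eq:braid} there are Lagrangian embeddings $\zeta_t\colon S^d\to U$, $0\le t\le1$, with $\zeta_0=\ell_{s_0}$ and $\zeta_1=\iota A_{s_0}\phi$ for some diffeomorphism $\phi$ of $S^d$. On the first collar we use the family $\Phi_s\zeta_t$, which ends at $\iota A_s\phi$. Since $A_s$ is defined for all $s\in D^q$, we can use the second collar to contract $A_s$ to the identity in $SO(d+1)$. The family then ends at $\iota\phi$.

We evaluate this family at $-o$. For $s\in D^q$, the point $\beta_s(-o)$ lies over $-c(s)\notin H$. It therefore lies in $X_2\setminus X_1$ and is fixed by the twist in $K$. The twist in $K_s$ takes it to $\beta_s(o)$, so
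\[
u(\ell_s(-o))=u_0(c(s)),\qquad s\in D^q.
\]
This map is induced by $\rho\circ c\colon(D^q,S^{q-1})\to(D^m,S^{m-1})$. It represents the suspension of $\rho\circ c|_{S^{q-1}}$, which is $\Sigma^2a\circ\Sigma b$.

The path $\zeta_t(-o)$ starts at the intersection point $\beta_{s_0}(o)\in K$ and ends in $K$. As $U$ is simply connected, it is homotopic in $U$, relative to its endpoints, to a path in $K$. Since $\Phi_s(K)=K$ and $u|_K=0$, the first collar does not change the homotopy class. The second collar maps into $K$ and does not change it either.

Finally, precompose the whole family with $\phi^{-1}$, and reparameterize the enlarged disk so that the family is smooth and is constant near the boundary. The homotopy class is independent of the evaluation point because $S^d$ is connected.
\end{proof}

\section{Lagrangian disks}\label{Sec:disks}

In this section we prove the results stated in Section \ref{Sec:intro}. It is convenient to modify the zero section of $T^*\R^n$, and to exchange positions and momenta at the end.

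\subsection{Admissible Lagrangians}
Let $Y\colon T^*\R^n\to\R^{m+1}$ record the last $m+1$ momentum coordinates. Call $L\subset T^*\R^n$ \emph{admissible} if it is the image of the zero section under a compactly supported Hamiltonian isotopy and $\nu\notin Y(L)$. The compactly supported map $Y|_L$ then defines a class
\[
[L]\in\pi_n(\R^{m+1}\setminus\{\nu\})=\pi_n(S^m).
\]

\begin{Lemma}\label{Lem:group}
The classes of admissible Lagrangians form a subgroup of $\pi_n(S^m)$.
\end{Lemma}

\begin{proof}
Translations of $\R^n$, and the reflection in the first coordinate, lift to symplectomorphisms which preserve $Y$. The reflection changes the sign of $[L]$. To add two classes, translate the two Hamiltonian isotopies so that their supports lie over disjoint balls, and compose them.
\end{proof}

\subsection{Lagrangian suspension}
After rescaling the parameter in Proposition \ref{Prop:spheres}, we may assume that $\ell_s$ is defined for all $s\in\R^q$ and equals $\iota$ outside a closed ball in $\{s_1>0\}\cap\inte D^q$. Consider the smooth families
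\[
\ell^t_s=\ell_{(\sqrt{s_1^2+t},\,s_2,\dots,s_q)},\qquad s\in D^q,\quad 0\le t\le1.
\]
They all equal $\iota$ near $\pa D^q$. The family $\ell^0$ consists of $\ell$ on $\{s_1\ge0\}$ and its mirror image on $\{s_1\le0\}$, while $\ell^1$ is constant.

The pull-back of $y\,dx$ by $\ell^t\colon S^d\times D^q\to X$ is exact on each sphere $S^d\times\{s\}$. We can therefore write it uniquely as $dS_t-\eta^t\cdot ds$, where $S_t$ vanishes on $\{o\}\times D^q$. Then
\[
(x,s)\longmapsto\big(\ell^t_s(x),\,s,\,\eta^t(x,s)\big)
\]
is a Lagrangian embedding into $X\times T^*D^q$. Its image $\Gamma_t$ is the product of $K$ and the zero section over any open set of parameters on which $\ell^t_s=\iota$. Choose $R>0$ such that $|\eta|\le R$ on all the $\Gamma_t$, where $\eta$ is the fiber coordinate of $T^*D^q$.

We next separate the two sheets of $X$. Choose a smooth non-decreasing function $\chi\colon\R\to\R$ which vanishes on $[-2,2]$ and satisfies $|\chi|>2R$ outside $(-3,3)$. Let $s'\in\R^{m+1}$ consist of the last $m+1$ coordinates of $s$. Since $q\ge m+2$, these do not include $s_1$. For $T\ge0$ put
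\[
G_T(x,s)=(2+s_1)\,\chi(g(x))+T\langle s',u_0(x)\rangle .
\]
Define $\Psi_T\colon X\times T^*D^q\to T^*(S^d\times D^q)$ to be the inclusion on $X_1\times T^*D^q$, and the inclusion followed by translation by $dG_T$ on $X_2\times T^*D^q$. Since $G_T=0$ where $|g|\le2$, this is a well-defined local symplectomorphism.

\begin{Lemma}\label{Lem:injective}
The map $\Psi_T$ is injective on $\{|\eta|\le R\}$.
\end{Lemma}

\begin{proof}
It suffices to compare a point from $X_1\setminus X_0$ with a point from $X_2\setminus X_0$, lying over the same $(x,s)$. If $2\le|g(x)|<3$, then $u_0$ vanishes near $x$. The $y$-component of the first image has norm less than $\delta$. That of the second lies within $\delta$ of $(1+(2+s_1)\chi'(g))\,dg$, so its norm exceeds $\delta$. If $|g(x)|\ge3$, then $|\pa G_T/\pa s_1|=|\chi(g(x))|>2R$, so the $\eta_1$-components of the images differ.
\end{proof}

\subsection{Twisting the framing}
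Represent $\gamma$ by a smooth map $S^d\to SO(q)$ which equals the identity outside a disk $\Delta\subset\{|g|<2\}$. Define embeddings of $S^d\times D^q$ in $\R^{d+1}\times\R^{q-1}=\R^n$ by
\[
\varphi_0(x,s)=\big((2+s_1)x,\,s_2,\dots,s_q\big),\qquad \varphi_\gamma(x,s)=\varphi_0(x,\gamma(x)s).
\]
Let $F(x,s)=u(\ell_s(x))$, and let $f_\gamma\in\pi_n(S^m)$ be the class of $F\circ\varphi_\gamma^{-1}$, extended by $0$. Define $f_0$ in the same way.

\begin{Lemma}\label{Lem:admissible}
Each of $f_\gamma$ and $f_0$ is the class of an admissible Lagrangian.
\end{Lemma}

\begin{proof}
The class $f_0$ is the special case of trivial $\gamma$. Use $\varphi_\gamma$ to regard $T^*(S^d\times D^q)$ as a subset of $T^*\R^n$. Remove the zero section over $S^d\times D^q$, and insert the image of $\Gamma_0$ under $\Psi_T$ where $s_1\ge0$ and under $\Psi_0$ where $s_1\le0$. Both pieces agree with the zero section near $\{s_1=0\}$ and near $S^d\times\pa D^q$. By Lemma \ref{Lem:injective} we obtain a Lagrangian embedding $L_T\colon\R^n\to T^*\R^n$.

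Decreasing $T$ to $0$, and then using $\Psi_0(\Gamma_t)$ for $0\le t\le 1$, gives a compactly supported Lagrangian isotopy from $L_T$ to the zero section. Since $H^1_c(\R^n;\R)=0$, it is induced by a compactly supported Hamiltonian isotopy.

On $X_2\times T^*D^q$ the maps $\Psi_T$ and $\Psi_0$ differ by the covector $T\,d\langle s',u_0\rangle$. On the support of this covector $\varphi_\gamma=\varphi_0$, so there the $\pa/\pa s'$ are the last $m+1$ coordinate vector fields of $\R^n$. Hence
\[
Y\circ L_T=Y\circ L_0+T\,F\circ\varphi_\gamma^{-1}.
\]
Take $T>\max|Y\circ L_0|$ and scale the fibers of $T^*\R^n$ by $1/T$. On the resulting Lagrangian, $Y$ differs from $F\circ\varphi_\gamma^{-1}$ by less than $1$. As $F$ takes values in the unit sphere around $\nu$, this Lagrangian is admissible and has class $f_\gamma$.
\end{proof}

\begin{Lemma}\label{Lem:difference}
We have $f_\gamma-f_0=\pm(\Sigma^2a\circ\Sigma b\circ J\gamma)$.
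\end{Lemma}

\begin{proof}
Homotope $F$ relative to $S^d\times\pa D^q$ so that $F(x,s)=F_0(s)$ for $x\in\Delta$. By Proposition \ref{Prop:spheres}, the map $F_0\colon D^q/\pa D^q\to S^m$ represents $\Sigma^2a\circ\Sigma b$. The representatives of $f_\gamma$ and $f_0$ now agree outside the ball $\varphi_0(\Delta\times D^q)$. On that ball they are the composites of $F_0$ with the two maps
\[
\Delta\times D^q\to D^q/\pa D^q,\qquad (x,s)\mapsto\gamma(x)^{-1}s\quad\text{and}\quad(x,s)\mapsto s.
\]
These agree on the boundary, and their difference class is $\pm J\gamma$ by the definition of $J$.
\end{proof}

\subsection{Proofs of the main results}

\subsubsection{Proof of Theorem \ref{Thm:realize}}\label{ssec:realize}
Lemmas \ref{Lem:group}, \ref{Lem:admissible} and \ref{Lem:difference} give an admissible Lagrangian of class $\Sigma^2a\circ\Sigma b\circ J\gamma$. The symplectomorphism $(x,y)\mapsto(y,-x)$ takes it to a nearby fiber $L$, which is the image of $T_0^*\R^n$ under a compactly supported Hamiltonian isotopy. The projection of $L$ misses the affine plane $\Pi=\R^k\times\{\nu\}$, and it represents the given class in $\R^n\setminus\Pi\simeq S^m$.

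Choose a large ball $B$ containing this projection, and close up $B\cap\Pi$ outside $B$ to an unknotted $k$-sphere $S$. The inclusion $B\setminus\Pi\to S^n\setminus S$ is a homotopy equivalence. It remains to apply the cotangent lift of a diffeomorphism of $\R^n$ which takes $S$ to $S^k$ and respects the orientations of the linking spheres. \qed

\subsubsection{Proof of Theorem \ref{Thm:main}}
For odd $N$, let $w_N\in\pi_{2N-1}(S^N)$ be the Whitehead square. It satisfies $2w_N=0$ and $\Sigma w_N=0$. It is the image under $J$ of the clutching class of $TS^N$, and $J$ commutes with stabilization up to sign \cite{JW}. Thus, if $S^N$ has $l$ independent vector fields, then $w_N=\Sigma^lJ\gamma'$ for some $\gamma'\in\pi_{N-1}(SO(N-l))$.

Let $\cE$ be the set of Proposition \ref{Prop:nonzero}. It contains the powers of $2$, so $\mu>2^{r+2}$ and hence $\mu\ge r+5$. By the Radon--Hurwitz construction, $S^{\mu-1}$, $S^{2\mu-1}$ and $S^{4\mu-1}$ have at least $r+3$, $r+4$ and $r+5$ independent vector fields. Put
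\[
m=\mu-1-r,\qquad p=2\mu-3-r,\qquad q=4\mu-5-r,\qquad d=4\mu-2.
\]
We can then choose $a\in\pi_{p-2}(S^{m-2})$, $b\in\pi_{q-1}(S^{p-1})$ and $\gamma\in\pi_d(SO(q))$ with
\[
\Sigma^{r+2}a=w_{\mu-1},\qquad \Sigma^{r+3}b=w_{2\mu-1},\qquad \Sigma^{r+4}J\gamma=w_{4\mu-1},
\]
and such that $J\gamma$ is itself a suspension. Theorem \ref{Thm:realize} applies with $i=r+3$ and $j=r+4$, since $p+2i+j=2\mu+2r+7\le d$. It gives a nearby fiber $L$ with the stated values of $n$ and $k$, and
\[
\Sigma^r[f_L]=\Sigma^{r+2}a\circ\Sigma^{r+1}b\circ\Sigma^rJ\gamma
\]
is non-zero by Proposition \ref{Prop:nonzero}. \qed

\subsubsection{Proof of Corollary \ref{Cor:closed}}
With the data just chosen, Section \ref{ssec:realize} gives a nearby fiber over $\R^n\setminus\Pi\cong S^m\times\R^{n-m}$ whose projection to $S^m$ is essential. Include $\R^{n-m}$ in $S^{n-m}$. The projection to $S^m$ is unchanged, and $L$ misses all fibers over $S^m\times\{\infty\}$. \qed

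\appendix

\section{A composition of Whitehead squares}\label{Sec:appendix}

In this appendix we prove the non-vanishing result used above. The notation is independent of that in Sections \ref{Sec:functions}--\ref{Sec:disks}.

\begin{Proposition}\label{Prop:nonzero}
There is a set $\cE$ of positive integers, containing the powers of $2$ and with $\#(\cE\cap[1,Z])=O((\log Z)^C)$, such that the following holds for even $\mu\notin\cE$. If the classes
\[
S^{8\mu-7}\xrightarrow{\ \xi_3\ }S^{4\mu-5}\xrightarrow{\ \xi_2\ }S^{2\mu-3}\xrightarrow{\ \xi_1\ }S^{\mu-1}
\]
are suspensions, with $\xi_1=w_{\mu-1}$, $\Sigma^2\xi_2=w_{2\mu-1}$ and $\Sigma^4\xi_3=w_{4\mu-1}$, then $\xi_1\circ\xi_2\circ\xi_3\ne0$.
\end{Proposition}

The composite is a threefold iterate of the map $P$ of the EHP sequence. For such elements and their relation to the Goodwillie tower, see \cite{Behrens,Nervo}. We show that every group from which it could be killed is zero for most $\mu$, by an argument with binary digits in the spirit of Wood's theorem \cite{Wood}.

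\subsection{The unstable Adams spectral sequence}
Let $\cA$ be the mod $2$ Steenrod algebra and $\cU$ the category of unstable $\cA$-modules. The lambda algebra $\Lambda$ has generators $\lambda_i$, $i\ge0$, of bidegree $(s,t)=(1,i+1)$. It has a basis of monomials $\lambda_{i_1}\cdots\lambda_{i_s}$ with $2i_l\ge i_{l+1}$, and differential
\[
\pa\lambda_i=\sum_{l\ge1}\binom{i-l}{l}\lambda_{i-l}\lambda_{l-1}.
\]
Here $\pa\lambda_i=0$ exactly when $i+1$ is a power of $2$. We call $s$ the filtration and $t-s$ the stem. Let $\Lambda(N)$ be the subcomplex spanned by $1$ and the basis monomials with $i_1<N$. We use the following standard facts \cite{6A,BC,BK,Singer}.
\begin{itemize}
\item There is a spectral sequence converging $2$-locally to $\pi_{N+t-s}(S^N)$, with
\[
E_2^{s,t}=H^{s,t}\Lambda(N)=\Ext^s_{\cU}(\Sigma^N\F,\Sigma^{N+t}\F).
\]
Its differential $d_l$ raises filtration by $l$ and lowers the stem by one. Suspension corresponds to the inclusions $\Lambda(N)\subset\Lambda(N+1)\subset\Lambda$.
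\item If $\xi$ and a suspension $\xi'$ are represented by cycles $z$ and $z'$, then $\xi\circ\xi'$ is represented by $zz'$, modulo higher filtration.
\item There are exact sequences $0\to\Lambda(N)\to\Lambda(N+1)\to\Lambda(2N+1)\to0$, where the last map sends $\lambda_Nz$ to $z$. The connecting map is $P[z]=[\pa\lambda_N\cdot z]$.
\end{itemize}
The next lemma is well known, and we include the argument.

\begin{Lemma}\label{Lem:detect}
Let $N$ be odd, with $N+1$ not a power of $2$. Then $w_N$ and all its desuspensions are represented by $\pa\lambda_N$.
\end{Lemma}

\begin{proof}
Since $\pa\lambda_{N+1}\equiv\lambda_N\lambda_0$ modulo $\Lambda(N)$, the homology of $\Lambda/\Lambda(N)$ in stems $\le N$ is spanned by $\lambda_N$. Hence $H\Lambda(N)\to H\Lambda$ is onto in stem $N$, and its kernel in stem $N-1$ is spanned by $[\pa\lambda_N]\ne0$. Differentials from stem $N$ land in filtration $\ge3$. By induction on the page, the map of spectral sequences therefore stays onto in stem $N$, and stays injective in stem $N-1$ in filtration $\ge3$.

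The class $w_N$ has order $2$ by \cite{Adams} and is stably trivial, so its filtration is at most $2$. There are no non-zero cycles of filtration $\le1$ in stem $N-1$. Thus $w_N$ has filtration $2$ and is represented by $\pa\lambda_N$. This is its only representing cycle, because $\Lambda(N)$ vanishes in stem $N$ in filtration $\le1$. A desuspension has filtration at least $2$, and so it is represented by the same cycle.
\end{proof}

\subsection{Sparseness}
Call an integer \emph{$C$-short} if it is a sum of at most $C$ terms of the form $\pm2^l$. Let $S=\F[x,y]$, with $x$ and $y$ of degree one and the usual action of $\cA$, and let $S_{e,f}=S/(x^{2^e},y^{2^f})$ for $e,f\ge0$. We abbreviate $\Tor^{\cA}_{s,t}(\F,M)$ to $\Tor_{s,t}(M)$. Its dual is $\Ext^s_{\cA}(M,\Sigma^t\F)$.

\begin{Lemma}\label{Lem:short}
For each $s$ there is a constant $C$, independent of $e$ and $f$, such that $t$ is $C$-short whenever $\Tor_{s,t}(S_{e,f})\ne0$.
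\end{Lemma}

\begin{proof}
We pass twice to an associated graded algebra and module. In each degree this can only enlarge $\Tor$.

First filter $\cA$ by powers of the augmentation ideal. By May \cite{MayThesis}, see also \cite[Section 3.2]{Ravenel}, the Milnor basis element $Sq(r_1,r_2,\dots)$ has filtration $\sum_l l\,\alpha(r_l)$, where $\alpha$ counts non-zero binary digits. The associated graded algebra $\cA'$ is the restricted enveloping algebra on elements $E_{ab}$, $0\le a<b$, dual to $\xi_{b-a}^{2^a}$. These satisfy $E_{ab}^2=0$ and $[E_{ab},E_{bc}]=E_{ac}$, and all other pairs commute.

Write each monomial of $S_{e,f}$ as a product of distinct factors $x_a=x^{2^a}$ and $y_a=y^{2^a}$. Give such a factor filtration $a-K$, where $K>e+f$, so that a carry $x_a^2=x_{a+1}$ strictly raises filtration. The Milnor coaction is multiplicative and sends $x_a$ to $\sum_{b\ge a}x_b\otimes\xi_{b-a}^{2^a}$. It follows that $S_{e,f}$ is a filtered module. Its associated graded module $S'$ is the exterior algebra on the $x_a$ for $a<e$ and the $y_a$ for $a<f$, and $E_{ab}$ acts as the derivation $x_a\mapsto x_b$, $y_a\mapsto y_b$.

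Both $\cA'$ and $S'$ are graded by weights $\nu=\sum\nu_a\epsilon_a$, where $x_a$ and $y_a$ have weight $\epsilon_a$, and $E_{ab}$ has weight $\epsilon_b-\epsilon_a$. If $\Tor_{s,t}(S_{e,f})\ne0$, then $\Tor^{\cA'}_s(\F,S')$ is non-zero in some weight $\nu$ with $t=\sum\nu_a2^a$. Fix such a weight.

Let $I$ be the set of even, or the set of odd, non-negative integers. Filter again, giving $E_{ab}$ filtration $2(b-a)-1$ and giving $x_a,y_a$ filtration $\psi(a)$, where $\psi(a+1)-\psi(a)$ is $1$ for $a\in I$ and $4$ otherwise. This respects weights. We have $\psi(b)-\psi(a)\ge2(b-a)-1$, with equality only if $a\in I$ and $b=a+1$. The new graded algebra is exterior on the $E_{ab}$, and only the $E_{a,a+1}$ with $a\in I$ act non-trivially.

By the K\"unneth formula, the new $\Tor$ is a tensor product. There is a divided power algebra for each $E_{ab}$ not of this form. For each $a\in I$ there is the $\Tor$ of the exterior algebra on $E_{a,a+1}$ acting on the block of variables with indices $a,a+1$. If $0\notin I$ there is also the exterior algebra on $x_0,y_0$. In particular $-s\le\nu_a\le s+2$ for all $a$.

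A tensor of homological degree $s$ has at most $s$ factors of positive homological degree, and these affect the weight in at most $2s$ blocks. For any other block, $(\nu_a,\nu_{a+1})$ is a weight of the cokernel of $E_{a,a+1}$ on that block. The monomials with $\nu_a<\nu_{a+1}$ are
\[
x_{a+1},\quad y_{a+1},\quad x_{a+1}y_{a+1},\quad x_ax_{a+1}y_{a+1},\quad x_{a+1}y_ay_{a+1}.
\]
They are the images of $x_a$, $y_a$, $x_ay_{a+1}$, $x_ax_{a+1}y_a$ and $x_ay_ay_{a+1}$, so they vanish in the cokernel.

Using both choices of $I$, we find that $\nu_a<\nu_{a+1}$ for at most $4s$ values of $a$. Since the $\nu_a$ are bounded and eventually zero, $\sum|\nu_a-\nu_{a+1}|$ is bounded in terms of $s$. The lemma follows from the identity $t=-\nu_0+\sum_a(\nu_a-\nu_{a+1})2^{a+1}$.
\end{proof}

Let $\lfloor N\rfloor_e$ and $\lceil N\rceil_e$ denote $N$ rounded down and up to a multiple of $2^e$. Note that $\lfloor N\rfloor_e=0$ for large $e$.

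\begin{Lemma}\label{Lem:support}
There is a constant $C$ with the following property. Suppose that $N\ge10$, $s\le5$ and $H^{s,t}\Lambda(N)\ne0$.
\begin{enumerate}
\item If $t\le3N+2$, then $t-\lfloor N\rfloor_e$ is $C$-short for some $e$.
\item If $t\le7N+6$, then $t-\lfloor N\rfloor_e-2\lfloor N\rfloor_f$ is $C$-short for some $e$ and $f$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first reduce to $\Ext$ over $\cA$. Let $D_b$ be the left derived functors of destabilization, the left adjoint of the inclusion of $\cU$ in $\cA$-modules. For unstable $M$ and $M'$ there is a Grothendieck spectral sequence
\[
\Ext^a_{\cU}(D_bM,M')\Longrightarrow\Ext^{a+b}_{\cA}(M,M'),\qquad D_0M=M.
\]
So if $\Ext^s_{\cU}(M,M')\ne0$, then either $\Ext^s_{\cA}(M,M')\ne0$ or $\Ext^{s-b-1}_{\cU}(D_bM,M')\ne0$ for some $b\ge1$. Iterating, we get
\[
\Tor_{s',N+t}(D_{b_1}\cdots D_{b_l}\Sigma^N\F)\ne0
\]
for some $s'\le5$ and some, possibly empty, sequence of positive integers $b_1,\dots,b_l$.

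Lannes and Zarati \cite[Th\'eor\`eme 2.5]{LZ} proved that $D_bM\cong\Sigma R_b\Sigma^{b-1}M$ for unstable $M$. Here $R_bM\subset\F[x_1,\dots,x_b]\otimes M$ is the Singer construction, generated over the Dickson algebra by the $b$-fold iterates of the total square $z\mapsto\sum x^{|z|-l}Sq^lz$. If $M$ starts in degree $c$, then $D_bM$ starts in degree $2^b(c+b-1)+1$. Applied to $\Sigma^N\F$, the functors $D_3$, $D_1D_2$, $D_2D_1$ and $D_1D_1D_1$ therefore give modules starting in degree at least $8N+7$. For $t\le7N+6$ only four modules remain:
\begin{align*}
&\Sigma^N\F, && D_1\Sigma^N\F=\Sigma^{N+1}y^N\F[y],\\
&D_1D_1\Sigma^N\F=\Sigma^{N+2}x^{N+1}v^NB, && D_2\Sigma^N\F=\Sigma^{N+2}(xv)^{N+1}S^{GL_2(\F)}.
\end{align*}
Here $v=y(x+y)$, and $B=\F[x,v]$ is the ring of invariants of the involution $\sigma\colon y\mapsto x+y$. The last two modules start in degree at least $4N+3$, so they do not occur in case (1).

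The module $\F=S_{0,0}$ is covered by Lemma \ref{Lem:short}. Next, let $h>0$ be divisible by $2^e$, and filter $y^h\F[y]$ by the ideals generated by $y^{\lceil h\rceil_f}$ for $f\ge e$. If $2^f$ divides $c$, then $Sq(y^c)=y^c(1+y)^c$ and $(1+y)^c\equiv1$ modulo $y^{2^f}$. The non-zero quotients are therefore
\begin{equation}\label{eq:dyadic}
\Sigma^{\lceil h\rceil_f}\,\F[y]/(y^{2^f}),\qquad f\ge e.
\end{equation}
The filtration is finite in each degree. With $h=N$ and $e=0$, Lemma \ref{Lem:short} now deals with the second module. This proves (1).

By transfer, $(xv)^{N+1}S^{GL_2(\F)}$ is a summand of $(xv)^{N+1}B$, since $\langle\sigma\rangle$ has odd index. There are also exact sequences
\[
0\to x^av^bB\to x^av^bS\xrightarrow{\,1+\sigma\,}x^{a+1}v^bB\to0.
\]
By induction on $s'$, it suffices to treat the modules $x^ay^b(x+y)^cS$ with $a,b,c$ within $6$ of $N$.

Filter such a module by raising the exponents in stages. At stage $e$ they are $\lceil a\rceil_e$, $\lceil b\rceil_e$, $\lceil c\rceil_e$. To reach stage $e+1$, add $2^e$ to those which are not divisible by $2^{e+1}$, one at a time. By symmetry, consider a step at which the exponent of $x$ is raised, and let $a',b',c'$ be the exponents before the step. They are divisible by $2^e$, so the quotient is
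\[
\Sigma^{a'}\F[x]/(x^{2^e})\otimes y^{b'+c'}\F[y].
\]
By \eqref{eq:dyadic}, this is in turn filtered by the modules $\Sigma^{a'+\lceil b'+c'\rceil_f}S_{e,f}$ with $f\ge e$. Now $a'-\lfloor N\rfloor_e$ is a bounded integer multiple of $2^e$, and $\lceil b'+c'\rceil_f-2\lfloor N\rfloor_f$ is a bounded integer multiple of $2^f$. Lemma \ref{Lem:short} gives (2).
\end{proof}

\subsection{Proof of Proposition \ref{Prop:nonzero}}
Let $\cE$ consist of the positive integers $\mu\le10$, together with those for which one of the groups
\begin{equation}\label{eq:groups}
H^{1,4\mu}\Lambda(4\mu),\quad H^{3,6\mu}\Lambda(2\mu),\quad H^{5,7\mu}\Lambda(\mu),\quad \bigoplus_{s\le4}H^{s,7\mu-5+s}\Lambda(\mu-1)
\end{equation}
is non-zero. The first group is non-zero exactly when $\mu$ is a power of $2$. If one of the others is non-zero and $\mu>10$, then Lemma \ref{Lem:support} shows, after enlarging $C$, that
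\begin{equation}\label{eq:count}
6\mu-2\lfloor\mu\rfloor_e\qquad\text{or}\qquad7\mu-\lfloor\mu\rfloor_e-2\lfloor\mu\rfloor_f
\end{equation}
is $C$-short for some $e$ and $f$.

For fixed $e$ and $f$, each function of $\mu$ in \eqref{eq:count} is at most two-to-one. To see this, cut the binary expansion of $\mu$ at the relevant positions, so that $\mu$ is the sum of segments $\mu_0,\mu_1,\dots$, listed from the lowest. The first function is $6\mu_0+4\mu_1$. The second is $7\mu_0+c\mu_1+4\mu_2$ with $c\in\{5,6\}$. Solve for the segments in order. Only the coefficient $6$ causes an ambiguity, and it concerns one binary digit.

For $\mu\le Z$ we may take $e,f\le\log_2Z+1$. The binary digits of a $C$-short integer change at most $2C$ times, so $[0,7Z]$ contains $O((\log Z)^{2C})$ such integers. This proves the bound on $\cE$.

Now let $\mu\notin\cE$ be even. By Lemma \ref{Lem:detect}, the composite $\xi_1\circ\xi_2\circ\xi_3$ is represented by
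\[
[\pa\lambda_{\mu-1}\cdot\pa\lambda_{2\mu-1}\cdot\pa\lambda_{4\mu-1}]\in H^{6,7\mu}\Lambda(\mu-1).
\]
This class is the image of $1$ under
\[
H^{0,0}\Lambda(8\mu-1)\xrightarrow{P}H^{2,4\mu}\Lambda(4\mu-1)\xrightarrow{P}H^{4,6\mu}\Lambda(2\mu-1)\xrightarrow{P}H^{6,7\mu}\Lambda(\mu-1).
\]
The kernels of these maps are quotients of the first three groups in \eqref{eq:groups}, so the class is non-zero. A differential hitting it would start in stem $7\mu-5$ and filtration at most $4$, that is, in the last group of \eqref{eq:groups}. That group is zero. The class is therefore non-zero in $E_\infty$, and $\xi_1\circ\xi_2\circ\xi_3\ne0$. \qed

\end{document}
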